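\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ee}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}{\mathrm{Tot\,Var}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\du}{\bar{\mathbf u}}
\newcommand{\dv}{\bar{\mathbf v}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\tn}[1]{\|#1\|_{\ast}}
\newcommand{\kn}[1]{[\![#1]\!]}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Vanishing viscosity solutions of $n\times n$ hyperbolic systems of constant
multiplicity on an interval, with the optimal convergence rate}
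\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem for $u^\ee_t+A(u^\ee)u^\ee_x=\ee u^\ee_{xx}$ on an interval,
with data of small total variation. The $n\times n$ matrix $A$ is diagonalizable and has real
eigenvalues of constant multiplicity. It need not be strictly hyperbolic, and both boundaries
may be characteristic.

We prove that the total variation of $u^\ee(t)$ is bounded uniformly in $t$ and $\ee$. If the
system is conservative, or if it is strictly hyperbolic, we also prove uniform $L^1$ stability
and convergence to a Lipschitz semigroup, with an $L^1$ error of order $\ee^{1/3}$. For non
characteristic boundaries the error estimate is uniform in time.

The exponent $1/3$ is optimal, even when all the fields are linearly degenerate. For a system
that is neither conservative nor strictly hyperbolic, the limit may fail to exist.
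\end{abstract}

\section{Introduction}

We are concerned with the limit as $\ee\to0^+$ of the solutions of
\begin{equation}\label{vv}
\left\{\begin{array}{l}
u^\ee_t+A(u^\ee)u^\ee_x=\ee u^\ee_{xx},\qquad x\in\,]0,l[,\quad t>0,\quad u^\ee\in\R^n,\\[1mm]
u^\ee(0,x)=\bar u_0(x),\\[1mm]
u^\ee(t,0)=\bar u_{b0}(t),\qquad u^\ee(t,l)=\bar u_{bl}(t),
\end{array}\right.
\end{equation}
when the data have small total variation and are close to a state $u^\ast$.

For the Cauchy problem, Bianchini and Bressan \cite{BB} proved uniform $BV$ bounds, $L^1$
stability and convergence for every strictly hyperbolic $A$, conservative or not. Haspot and
Jana \cite{HJ} obtained $BV$ bounds for a class of nonlinear viscosities. The problem on a half
line, with a possibly characteristic boundary, was treated by Ancona and Bianchini \cite{AB}.
The problem \eqref{vv} with two boundaries was solved by Spinolo \cite{Sp} for smooth data and
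for $2\times2$ triangular matrices with eigenvalues $\lambda_1<0<\lambda_2$. All these works
assume strict hyperbolicity. For physical viscosities, Ancona, Marson and Spinolo \cite{AMS}
constructed inviscid solutions that satisfy the boundary condition selected by the viscous
system, and Meng and Vasseur \cite{MV} justified the inviscid limit for barotropic outflow.

Less is known about the speed of convergence. On the whole line the error is of order
$\sqrt\ee$ for scalar equations \cite{Ku}, and at most of order $\sqrt\ee\,|\ln\ee|$ for
genuinely nonlinear systems \cite{BY}. For scalar equations in a bounded multidimensional
domain, a bound of order $\ee^{1/3}$ was proved in \cite{DIV}.

Here we remove from the theorems of \cite{Sp} the restrictions on the size and the form of
$A$, on the sign of the eigenvalues and on the regularity of the data. We also go beyond strict
hyperbolicity, and we determine the convergence rate. The matrix $A$ is smooth near $u^\ast$,
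and we use two hypotheses.
\begin{itemize}
\item[(H1)] $A(u)$ is diagonalizable, and its eigenvalues
$\lambda_1(u)\le\dots\le\lambda_n(u)$ are real and have multiplicities independent of $u$.
\item[(H2)] Either $A=Df$ for some flux $f$, or all the eigenvalues are simple.
\end{itemize}
For instance, plane waves of the Euler equations in two or three dimensions are governed by a
system that satisfies (H1) and (H2) and is not strictly hyperbolic.

Let $\cD_\delta$ be the set of data $\du=(\bar u_0,\bar u_{b0},\bar u_{bl})$ such that each of
the three functions has total variation at most $\delta$ and stays within distance $\delta$ of
$u^\ast$. No compatibility is required at the corners. Solutions of \eqref{vv} are meant in the
sense of Duhamel's formula, see Section \ref{s:short}. In the following statements $\delta_1>0$
and $C$ depend only on $A$ and $u^\ast$.

\begin{teo}\label{T1}
Assume (H1), and let $\delta\le\delta_1$, $\du\in\cD_\delta$, $0<\ee\le l$. Then \eqref{vv} has
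a unique global solution, and for all $t,s\ge0$
\begin{gather}
\bv\{u^\ee(t)\}+\|u^\ee(t)-u^\ast\|_{L^\infty}\le C\delta,\label{bv}\\
\|u^\ee(t)-u^\ee(s)\|_{L^1}\le C\delta\big(|t-s|+\sqrt{\ee|t-s|}\,\big).\label{time}
\end{gather}
If (H2) also holds and $v^\ee$ is the solution with data $\dv\in\cD_\delta$, then
\begin{equation}\label{stab}
\|u^\ee(t)-v^\ee(t)\|_{L^1}\le C\|\bar u_0-\bar v_0\|_{L^1}
+C\int_0^t\Big(1+\sqrt{\frac{\ee}{t-s}}\,\Big)
\big(|\bar u_{b0}-\bar v_{b0}|+|\bar u_{bl}-\bar v_{bl}|\big)(s)\,ds.
\end{equation}
\end{teo}

\begin{teo}\label{T2}
Assume (H1) and (H2), and let $\delta\le\delta_1$, $\du\in\cD_\delta$. For every $t\ge0$,
$u^\ee(t)$ converges in $L^1$ as $\ee\to0^+$ to a function $\cS_t[\du]$, and for $0<\ee\le l$
\begin{equation}\label{rate}
\|u^\ee(t)-\cS_t[\du]\|_{L^1}\le C\delta\big(\ee^{1/3}t^{2/3}+\sqrt{\ee t}\,\big).
\end{equation}
If $\det A(u^\ast)\ne0$, one can replace $t$ by $\min\{t,l\}$ on the right hand side. The limit
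has the semigroup property
$\cS_{t+s}[\du]=\cS_t\big[\cS_s[\du],\bar u_{b0}(\cdot+s),\bar u_{bl}(\cdot+s)\big]$, and for
$\dv\in\cD_\delta$
\begin{equation}\label{lip}
\|\cS_t[\du]-\cS_s[\dv]\|_{L^1}\le C\Big(\|\bar u_0-\bar v_0\|_{L^1}
+\|\bar u_{b0}-\bar v_{b0}\|_{L^1(0,t)}+\|\bar u_{bl}-\bar v_{bl}\|_{L^1(0,t)}+\delta|t-s|\Big).
\end{equation}
\end{teo}

The third theorem shows that the exponent cannot be improved and that (H2) cannot be dropped.

\begin{teo}\label{T3}
Let $l=3$.
\begin{itemize}
\item[(i)] There is a strictly hyperbolic system of three conservation laws, with only linearly
degenerate fields, with the following property. For every small $\delta>0$ there are
$c_\delta>0$, $\ee_k\to0$ and $\du_k\in\cD_\delta$ such that the corresponding solutions satisfy
$\|u^{\ee_k}(1)-\cS_1[\du_k]\|_{L^1}\ge c_\delta\,\ee_k^{1/3}$.
\item[(ii)] There is a $4\times4$ system satisfying (H1) with the following property. For every
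small $\delta>0$ there is $\du\in\cD_\delta$ such that $u^\ee(2)$ has no limit, not even a weak
one, as $\ee\to0^+$.
\end{itemize}
\end{teo}

\begin{rem}
The square root in \eqref{stab} does not appear in the statement of \cite{Sp}, but it is needed
for $\ee>0$. For the heat equation, a boundary pulse of unit height and duration $\tau\ll\ee$
injects a mass of order $\sqrt{\ee\tau}$.
\end{rem}

\begin{rem}
Diagonalizability at each state is not enough for \eqref{bv}. The system $u_{1t}=u_{3t}=0$,
$u_{2t}+u_3^2u_{2x}+u_3u_{1x}=0$ has this property. If $u_3\equiv\kappa\ne0$ it is linear, and a
jump of size $\delta$ in $u_1$ produces a wave of size $\delta/\kappa$ in $u_2$.
\end{rem}

\begin{rem}
No constant depends on $l$. Sending one or both end points to infinity, with $\ee$ fixed, one
obtains the same results on a half line and on the line. To our knowledge, the case of multiple
eigenvalues is new for the Cauchy problem too. We do not study the boundary traces of the
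limit. Under the hypotheses of \cite{Sp}, they are described there in terms of boundary layers.
\end{rem}

We now outline the proof. By an affine change of the unknown we take $u^\ast=0$ and
$A(0)=\mathrm{diag}(\lambda_1^\ast,\dots,\lambda_n^\ast)$. We extend $A$ from a neighborhood of
the origin to a smooth function with compact support. The function
$u(t,x)=u^\ee(\ee t,\ee x)$ solves
\begin{equation}\label{resc}
u_t+A(u)u_x=u_{xx},\qquad x\in I=\,]0,L[,\qquad L=l/\ee\ge1,
\end{equation}
with rescaled data $u_0,u_{b0},u_{bL}$ of the same size. The linearized operator is
\begin{equation}\label{lin}
\cL z=z_t-\big(z_x-A(u)z\big)_x-Q(u_x,z),\qquad Q(a,b)=(DA(u)a)b-(DA(u)b)a.
\end{equation}
The form $Q$ is antisymmetric, and it vanishes if $A=Df$. We have $\cL u_x=\cL u_t=0$.

Section \ref{s:par} contains the estimates on the parabolic time scale. In Section \ref{s:dec}
we decompose $u_x$, $u_t$ and all first order perturbations along a single frame, which
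diagonalizes the operator $\partial_x-A(u(t,x))$. The first step is the Riccati transformation
from the theory of exponential dichotomies \cite{Co}. A second step deals with multiple
eigenvalues. The frame depends on $u$ in a non local way, and it takes the place of the
travelling wave and boundary layer profiles of \cite{BB,AB,Sp}. The resulting source terms are
$2\times2$ determinants, whose columns are evaluated at two nearby points.

In Section \ref{s:bv} we bound these determinants by weighted versions of the interaction and
area functionals of \cite{BB}, and we prove \eqref{bv}. Stability follows in Section
\ref{s:stab} from the same bounds and from the homotopy argument used in \cite{BB,Sp}. In
Section \ref{s:lim} we estimate $\partial_\ee u^\ee$ in $L^1$, as one does in the sup norm for
Hamilton--Jacobi equations \cite{Ev}. The tool is a variant of the length functional of
\cite{BB}. This gives both the existence of the limit and the rate, with no need for a Riemann
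solver. Theorem \ref{T3} is proved in the Appendix.

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $A$, and $\|\cdot\|_p$ for the
$L^p$ norm in space. We write $i\sim j$ if $\lambda_i^\ast=\lambda_j^\ast$.

\section{Parabolic estimates}\label{s:par}

\subsection{The convolution kernels}

Let $E(t)$ be the heat semigroup on $I$ with zero Dirichlet conditions. Let $\Upsilon(t,x)$
solve the heat equation with zero initial datum, $\Upsilon(t,0)=1$ and $\Upsilon(t,L)=0$. We set
\[
\dist(x)=\min\{x,L-x\},\quad\rho=\min\{1,\dist\},\quad
\tn{f}=\|f\|_1+\|\rho f\|_\infty,\quad\kappa(t)=1+t^{-1/2}.
\]
The following bounds are proved in Appendix \ref{a:ker}.

\begin{pro}\label{p:ker}
For all $t>0$ and $L\ge1$,
\begin{gather}
\|\partial_xE(t)f\|_1\lesssim t^{-1/2}\|f\|_1,\qquad
\|\partial_xE(t)f\|_1+t^{1/2}\|\partial_x^2E(t)f\|_1\lesssim\bv\{f\}+\|f\|_\infty,\label{k1}\\
\tn{E(t)f}\lesssim\kappa(t)\|\rho f\|_1,\qquad\tn{E(t)f_x}\lesssim\kappa(t)\tn f,\label{k2}\\
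\|\Upsilon_x(t)\|_1=1,\qquad\tn{\Upsilon_t(t)}\lesssim\kappa(t).\label{k3}
\end{gather}
\end{pro}

\subsection{Short time estimates}\label{s:short}

Extend the boundary data by zero to $t<0$. The solution of the heat equation with the data of
\eqref{resc} is
\[
U(t,x)=E(t)u_0(x)+\int_{[0,t[}\Upsilon(t-s,x)\,du_{b0}(s)+\int_{[0,t[}\Upsilon(t-s,L-x)\,du_{bL}(s).
\]
By \eqref{k1} and \eqref{k3},
\begin{equation}\label{U}
\|U_x(t)\|_1\lesssim\delta,\qquad\int_0^T\|U_{xx}\|_1\,dt\lesssim\delta(1+T).
\end{equation}
A solution of \eqref{resc} is a function $u$ such that $X(u)=\|u\|_\infty+\|u_x\|_1$ is bounded
on bounded time intervals and
\begin{equation}\label{duh}
u(t)=U(t)-\int_0^tE(t-s)\big(A(u)u_x\big)(s)\,ds.
\end{equation}
We call the data \emph{regular} if they are smooth and vanish near the two corners. For regular
data, since $A$ is bounded, the standard theory \cite{LSU} gives a global solution. It is smooth
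up to the boundary and depends smoothly on parameters. By the equation, all its derivatives
vanish at the corners.

\begin{pro}\label{p:short}
Let $\delta\le1$. For regular data in $\cD_\delta$ one has
$\int_0^1\|u_t\|_1\,dt\lesssim\delta$. For arbitrary data in $\cD_\delta$ there is a unique
solution. It is the limit in $L^1(I)$, at each time, of solutions with regular data in
$\cD_{3\delta}$ that converge a.e.\ to the given ones.
\end{pro}

\begin{proof}
By \eqref{k1}, \eqref{U}, \eqref{duh} and Gronwall's lemma, $X(u(t))\le C_T\delta$ for $t\le T$.
Since $\|u_x\|_\infty\le\|u_x\|_1+\|u_{xx}\|_1$, for regular data and $t\le1$ we also get
\[
\|u_{xx}(t)\|_1\lesssim\|U_{xx}(t)\|_1+\int_0^t(t-s)^{-1/2}\big(\delta+\|u_{xx}(s)\|_1\big)ds.
\]
Multiplying by $e^{-\mu t}$ with $\mu$ large and integrating, we find
$\int_0^1\|u_{xx}\|_1\lesssim\delta$. This gives the first claim.

For two solutions $u,u'$ and $t\le T$ we have in the same way
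\[
X\big((u-u')(t)\big)\le X\big((U-U')(t)\big)+C_T\int_0^t(t-s)^{-1/2}X\big((u-u')(s)\big)ds.
\]
Hence $\int_0^TX(u-u')\le C_T\int_0^TX(U-U')$, which proves uniqueness. Cutting off near the
corners and mollifying, we find regular data in $\cD_{3\delta}$ that converge a.e. The
corresponding functions $U_k(t)$ tend to $U(t)$ in $L^1$ for each $t$. By \eqref{U} and
interpolation, $\int_0^TX(U_k-U)\to0$. We can therefore pass to the limit in \eqref{duh}.
\end{proof}

It is thus enough to prove \eqref{bv}--\eqref{stab} for regular data, and we assume from now on
that the data are regular.

\subsection{A boundary corrector}

\begin{lem}\label{l:flat}
There is $\mu>0$, depending only on $A$, with the following property. Assume
$\|u_x\|_1\le1$ on $[0,T]$. Let $z^\flat$ solve $\cL z^\flat+\mu z^\flat=0$, with zero initial
datum and with smooth boundary values that vanish near $t=0$. If
$\zeta(t)=|z^\flat(t,0)|+|z^\flat(t,L)|$, then
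\[
\int_0^T\tn{z^\flat}\,dt\lesssim\int_0^T\zeta\,dt,\qquad
\tn{z^\flat(t)}\lesssim\int_0^t\kappa(t-s)\zeta(s)\,ds.
\]
\end{lem}

\begin{proof}
Let $a(t)=\tn{z^\flat(t)}$ and $\kappa_\mu=e^{-\mu t}\kappa$. We have $\tn{Az^\flat}\lesssim a$
and $\|\rho\,Q(u_x,z^\flat)\|_1\lesssim a$. Duhamel's formula, \eqref{k2} and \eqref{k3} give
$a\le C\kappa_\mu*(\zeta+a)$. Choose $\mu$ so that $C\int\kappa_\mu\le1/2$. Then
$a\le\sum_{j\ge1}(C\kappa_\mu)^{*j}*\zeta$. The sum of the kernels has integral at most $1$. It
is also $\lesssim\kappa$, because $\kappa_\mu*\kappa_\mu$ is bounded.
\end{proof}

\section{Gradient decomposition}\label{s:dec}

Fix $c>0$ such that $8c$ is smaller than $1$ and than all the nonzero numbers
$|\lambda_i^\ast|$, $|\lambda_i^\ast-\lambda_j^\ast|$. In Sections \ref{s:dec} and \ref{s:bv} we
work on a time interval $[0,T]$ on which
\begin{equation}\label{apriori}
\|u(t)\|_\infty+\|u_x(t)\|_1\le\delta_0,
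\end{equation}
where $\delta_0$ is a small constant depending only on $A$. The symbol $\iint$ denotes the
integral over $[0,T]$ and over the space variables, which range in $I$ or in $I^2$. For scalar
functions $f,q$ on $I$ and for $\Phi$ on $I^2$, all depending also on time, we set
\[
(f\otimes q)(x,y)=f(x)q(y),\qquad f\wedge q=f\otimes q-q\otimes f,\qquad
\kn\Phi=\iint e^{-c|x-y|}|\Phi|.
\]

\subsection{The frame}

Let $\beta(t)=|u_{b0}'(t)|+|u_{bL}'(t)|$ and
\[
e(t)=\beta(t)+\int_Ie^{-cy}|u_t(y)|\,dy
+\int_{I^2}e^{-c|x-y|}\big|u_t(x)u_x(y)^\top-u_x(x)u_t(y)^\top\big|\,dx\,dy.
\]

\begin{pro}\label{p:frame}
Assume (H1). There are smooth matrices $R(t,x)$ and
$\Lambda(t,x)=\mathrm{diag}(\hat\lambda_1,\dots,\hat\lambda_n)$ such that
\begin{equation}\label{gauge}
R_x=A(u)R-R\Lambda,\qquad|R-\Id|\le\tfrac12,\qquad
|\hat\lambda_i-\lambda_i^\ast|\le\tfrac c4,\qquad|\hat\lambda_{ix}|\le1,
\end{equation}
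and $\hat\lambda_i=\hat\lambda_j$ if $i\sim j$. Moreover, for all $g,h\in\R^n$ and $x\in I$,
\begin{equation}\label{jac}
|R_x(x)g-R_t(x)h|\lesssim\int_Ie^{-c|x-y|}\big|g\,u_x(y)^\top-h\,u_t(y)^\top\big|\,dy+e(t)|h|.
\end{equation}
The matrices $R(t,\cdot)$ and $\Lambda(t,\cdot)$ depend only on $u(t,\cdot)$.
\end{pro}

\begin{proof}
\emph{Step 1: separation of the families.} The relation $\sim$ divides every matrix $M$ into
blocks. We denote by $M^d$ its block diagonal part. Extend $u(t,\cdot)$ to $\R$ by its boundary
values. We look for $Y=(\hat u,Z)$, with $\hat u\in\R^n$ and $Z$ a matrix with $Z^d=0$, solving
on $\R$
\begin{equation}\label{ric}
\hat u_x=u-\hat u,\qquad Z_x=A(u)(\Id+Z)-(\Id+Z)\big(A(u)(\Id+Z)\big)^d.
\end{equation}
The last expression has zero block diagonal part, so the system is consistent. Write it as
$Y_x=H(u,Y)$. We have $H(0,0)=0$, and $H_0=D_YH(0,0)$ is the map
$(\hat u,Z)\mapsto(-\hat u,A(0)Z-ZA(0))$. This map is diagonal, with real entries of modulus at
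least $8c$. Hence $\partial_x-H_0$ has a Green function $\mathcal G$ on $\R$ with
$|\mathcal G(x)|\le e^{-8c|x|}$. By the implicit function theorem in the space of bounded
continuous functions, the equation $Y=\mathcal G*(H(u,Y)-H_0Y)$ has a unique small solution. It
satisfies $|Y|\lesssim\delta_0$ and depends smoothly on $t$. By \eqref{ric} it is smooth on
$[0,T]\times\bar I$.

The derivatives $Y_x$ and $Y_t$ are bounded solutions of the same linear equation
\[
\partial_xY_\sigma=D_YH(u,Y)Y_\sigma+D_uH(u,Y)u_\sigma,\qquad\sigma=x,t.
\]
Since $|D_YH-H_0|\lesssim\delta_0$, a Neumann series gives
$Y_\sigma(x)=\int_\R\mathcal K(t,x,y)u_\sigma(y)\,dy$, where the kernel does not depend on
$\sigma$ and $|\mathcal K|\lesssim e^{-2c|x-y|}$. Outside $I$ we have $u_x=0$ and
$|u_t|\le\beta$. Therefore
\begin{equation}\label{Y}
Y_x=\int_I\mathcal K\,u_x\,dy,\qquad Y_t=\int_I\mathcal K\,u_t\,dy+O(\beta).
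\end{equation}

\emph{Step 2: reduction of each block to a scalar.} Set $\hat\lambda_i=\lambda_i(\hat u)$ and
\[
M(u,Y)=\big(A(u)(\Id+Z)\big)^d-\Lambda.
\]
The bounds on $\hat\lambda_i$ hold for $\delta_0$ small. Suppose that $H(u,Y)=0$. Then
$\hat u=u$, and $(A(u)(\Id+Z))^d$ is similar to $A(u)$. By (H1) each of its blocks is
diagonalizable. Being close to some $\lambda_i^\ast\Id$, the block has the single eigenvalue
$\lambda_i(u)$. Thus $M=0$ wherever $H=0$. Since $(u,H)$ are local coordinates near the origin,
Taylor's formula gives
\[
M(u,Y)=\mathcal C(u,Y)H(u,Y),
\]
where $\mathcal C(u,Y)$ is a linear map into the block diagonal matrices, smooth in $(u,Y)$.
Along the solution, $M=\mathcal CY_x$. Define
\[
V_x=MV,\quad V(t,0)=\Id,\qquad R=(\Id+Z)V.
\]
By \eqref{Y}, $\|M\|_1\lesssim\delta_0$, so $|V-\Id|\lesssim\delta_0$. The matrix $V$ is block
diagonal and hence commutes with $\Lambda$. Now \eqref{gauge} follows from \eqref{ric}.

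\emph{Step 3: the time derivative.} Let $M^0=\mathcal CY_t$ and $W=V_t-M^0V$. Then
\[
W_x=MW+\big(M_t-M^0_x+MM^0-M^0M\big)V,\qquad W(t,0)=-M^0(t,0).
\]
The second derivatives of $Y$ cancel in $M_t-M_x^0=\mathcal C_tY_x-\mathcal C_xY_t$. So the
expression in parentheses is bounded by a constant times
\[
|u_tY_x^\top-u_xY_t^\top|+|Y_tY_x^\top-Y_xY_t^\top|.
\]
We insert \eqref{Y} and use $e^{-2c|\cdot|}*e^{-2c|\cdot|}\lesssim e^{-c|\cdot|}$. This shows
that the integral over $I$ of the last expression is $\lesssim e(t)$. Also
$|M^0(t,0)|\lesssim e(t)$ by \eqref{Y}. Hence $|W|\lesssim e(t)$. Let $\mathcal T(t,x)$ be the
bounded linear map $Y'=(\hat u',Z')\mapsto Z'V+(\Id+Z)(\mathcal CY')V$. We have shown that
\[
R_x=\mathcal TY_x,\qquad R_t=\mathcal TY_t+O(e(t)).
\]
Inserting \eqref{Y} once more we obtain \eqref{jac}.
\end{proof}

\subsection{The equations satisfied by the components}

If $z=Rh$, then $z_x-A(u)z=R(h_x-\Lambda h)$ by \eqref{gauge}. In particular, we have
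\begin{equation}\label{dec}
u_x=Rv,\qquad u_t=Rw,\qquad w=v_x-\Lambda v,
\end{equation}
where the first two relations define $v$ and $w$. For any smooth $z=Rh$, \eqref{lin} becomes
\begin{equation}\label{eqh}
h_t=g_x+S,\qquad g=h_x-\Lambda h,\qquad RS=R_xg-R_th+Q(u_x,z)+\cL z.
\end{equation}
For $z=u_x$ we have $h=v$ and $g=w$, and the last two terms vanish. By \eqref{jac}, any two
vector functions $g,h$ satisfy
\begin{equation}\label{src}
\iint|R_xg-R_th|\lesssim\cI(h,g)+\cE\sup_t\|h\|_1,
\end{equation}
where
\[
\cI(h,g)=\sum_{i,j}\kn{g_i\otimes v_j-h_i\otimes w_j},\qquad
\cE=\delta+\iint e^{-cx}|w|+\cI(v,w).
\]

\subsection{Boundary conditions}

At the boundary the flux $w$ of $v$ is bounded by $C\beta$, whose integral in time is
$\lesssim\delta$. We next remove the data from $w$ itself. Fix a smooth nondecreasing function
$\chi(t)$, equal to $0$ near $t=0$ and to $1$ for $t\ge1$. Let $w^\flat$ be the corrector of
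Lemma \ref{l:flat} with the same boundary values as $\chi u_t$. We split
\begin{equation}\label{pr}
w=p+r,\qquad Rp=\chi u_t-w^\flat,\qquad Rr=(1-\chi)u_t+w^\flat.
\end{equation}
Then $p$ vanishes at $t=0$ and at $x=0,L$, and $\cL(Rp)=\chi'u_t+\mu w^\flat$. By Proposition
\ref{p:short} and Lemma \ref{l:flat},
\begin{equation}\label{r}
\iint|r|+\iint|\cL(Rp)|+\int_0^T\tn{w^\flat}\,dt\lesssim\delta.
\end{equation}

\section{BV estimates}\label{s:bv}

\subsection{Elementary estimates}

We consider two settings. Either $\Omega=I$ and the drift is $b=\hat\lambda_i(t,x)$, or
$\Omega=I^2$ and $b=(\hat\lambda_i(t,x),\hat\lambda_j(t,y))$. A \emph{density} is a smooth
function $\Phi$ on $[0,T]\times\bar\Omega$, together with smooth functions $F$ and $S$, such that
\begin{equation}\label{dens}
\Phi_t=\operatorname{div}J+S,\qquad J=\nabla\Phi-b\Phi+F.
\end{equation}
The values of $\Phi$ may be vectors or complex numbers; we identify $\mathbb C$ with $\R^2$. We
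call $J=J[\Phi]$ the flux and $S$ the source. With the convention $0/0=0$, and denoting by
$\mathbf n$ the outer normal, we set
\[
N_0(\Phi)=\|\Phi(0)\|_1+\iint\Big(|S|+\frac{|F|^2}{|\Phi|}\Big),\qquad
N(\Phi)=N_0(\Phi)+\int_0^T\!\!\int_{\partial\Omega}|J\cdot\mathbf n|.
\]
The term $F$ will be different from zero only in Section \ref{s:lim}. The first lemma is a
weighted form of Kato's inequality; a scalar version is used in \cite{Sp}.

\begin{lem}\label{l:kato}
Let $\Phi$ be a density and let $P:\bar\Omega\to[0,1]$ be Lipschitz continuous. Then
\begin{gather}
\|\Phi(t)\|_1\le N(\Phi)\qquad\text{for }t\le T,\label{mass}\\
\iint\Big(\nabla P\cdot\nabla|\Phi|-\big(b\cdot\nabla P+\tfrac14|\nabla P|^2\big)|\Phi|\Big)
\le2N(\Phi).\label{kato}
\end{gather}
For $t=T$, \eqref{mass} remains true if $|S|$ is replaced by $S\cdot\Phi/|\Phi|$ in the
definition of $N$. If $\Phi=0$ on $\partial\Omega$, one can replace $N$ by $N_0$.
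\end{lem}

\begin{proof}
Let $m=(|\Phi|^2+\nu^2)^{1/2}$ with $\nu>0$, and let $\mathcal H$ be the Hessian of $m$ with
respect to $\Phi$. An integration by parts gives
\[
\begin{split}
\frac d{dt}\int Pm={}&\int P\,S\cdot\frac\Phi m+\int_{\partial\Omega}P\,(J\cdot\mathbf n)\cdot\frac\Phi m
-\int\nabla P\cdot\Big(\nabla m-b\frac{|\Phi|^2}m+F\cdot\frac\Phi m\Big)\\
&-\int P\,\mathcal H(\nabla\Phi,\nabla\Phi+F)+\int P\,\mathcal H(\nabla\Phi,b\Phi).
\end{split}
\]
Since $0\le\mathcal H\le1/m$, we have
$-\mathcal H(\nabla\Phi,\nabla\Phi+F)\le\frac14\mathcal H(F,F)\le|F|^2/(4|\Phi|)$. The vector
$\mathcal H\Phi=\nu^2\Phi/m^3$ is bounded and tends to zero pointwise as $\nu\to0$, so the last
term disappears in the limit. We integrate in time and let $\nu\to0$. The choice $P\equiv1$
gives \eqref{mass}. For \eqref{kato} we also use
$|\nabla P||F|\le\frac14|\nabla P|^2|\Phi|+|F|^2/|\Phi|$.
\end{proof}

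Densities with the same drift can be added, and we use two further operations. If $f,q$ are
densities on $I$, then $f\otimes q$ is a density on $I^2$, with
\[
J=(J[f]\otimes q,\ f\otimes J[q]),\qquad F=(F_f\otimes q,\ f\otimes F_q),\qquad
S=S_f\otimes q+f\otimes S_q.
\]
By \eqref{mass}, $N(f\otimes q)\lesssim N(f)N(q)$. Next, if $a$ is smooth and independent of
time, then
\begin{equation}\label{mult}
J[a\Phi]=aJ[\Phi],\qquad F_{a\Phi}=aF-\Phi\nabla a,\qquad S_{a\Phi}=aS-\nabla a\cdot J[\Phi].
\end{equation}

\begin{lem}\label{l:dir}
Let $q$ be a density on $I$ such that $q$ and $F$ vanish at $x=0,L$. Then
\[
N(q)+\iint e^{-c\dist(x)}|q|\lesssim N_0(q).
\]
\end{lem}

\begin{proof}
By symmetry we only consider the end point $x=0$. If $\gamma>0$ and $\hat\lambda_i\le\gamma/4$,
\eqref{kato} with $P=1-e^{-\gamma x}$ gives $\gamma^2\iint e^{-\gamma x}|q|\le4N_0(q)$. Letting
$\gamma\to\infty$ we bound the integral of $|q_x(t,0)|=|J(t,0)|$. If $\lambda_i^\ast\le0$ we
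may take $\gamma=c$, and we obtain the weighted estimate. Otherwise $\hat\lambda_i\ge7c$, and
the weighted estimate follows from the choice $P=e^{-cx}$.
\end{proof}

\begin{lem}\label{l:grad}
Let $\Phi$ be a density and let $\omega:\bar\Omega\to\,]0,1]$ be Lipschitz continuous, with
$|\nabla\omega|\le2\omega$. Then
\[
\iint\omega\big(|\nabla\Phi|+|J|\big)\lesssim N(\Phi)+\iint\omega\big(|\Phi|+|F|+|\nabla F|\big).
\]
\end{lem}

\begin{proof}
The Neumann heat kernel $G_\Omega(t,X,X')$ is the sum of the Gaussians centered at the
reflections of $X'$. No reflection is closer to $X\in\Omega$ than $X'$ itself, and
$\omega(X)\le e^{2|X-X'|}\omega(X')$. Unfolding the sum we get, with absolute constants,
\[
\int_\Omega\omega(X)|\nabla_XG_\Omega(t,X,X')|\,dX\le Ct^{-1/2}e^{Ct}\omega(X').
\]
We apply Duhamel's formula to the problem
\[
\Phi_t-\Delta\Phi+\sigma\Phi=\sigma\Phi+S+\operatorname{div}(F-b\Phi),\qquad
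\partial_{\mathbf n}\Phi=(J-F+b\Phi)\cdot\mathbf n.
\]
Recall that $b$ and $\nabla b$ are bounded, and that
$\int_{\partial\Omega}\omega|f|\lesssim\int_\Omega\omega(|f|+|\nabla f|)$ because $L\ge1$. For
large $\sigma$ we find
\[
\iint\omega|\nabla\Phi|\le C\sigma^{-1/2}
\Big(N(\Phi)+\iint\omega\big(\sigma|\Phi|+|\nabla\Phi|+|F|+|\nabla F|\big)\Big).
\]
It remains to fix $\sigma$ so that $C\sigma^{-1/2}\le1/2$.
\end{proof}

\subsection{Interaction functionals}

The next two lemmas adapt the transversal interaction functional and the area functional of
\cite{BB}.

\begin{lem}\label{l:trans}
Let $q$ be as in Lemma \ref{l:dir}, with drift $\hat\lambda_i$. Let $f$ be a density with drift
$\hat\lambda_j$, where $i\not\sim j$. Then $\kn{q\otimes f}\lesssim N(q)N(f)$.
\end{lem}

\begin{proof}
Let $P_1:\R\to[0,1]$ satisfy $|P_1'(s)|=c/(\pi\cosh cs)$ and
$(\lambda_i^\ast-\lambda_j^\ast)P_1'<0$. Then $|P_1''|\le c|P_1'|$. Take a smooth map
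$\vartheta:\bar I\to\bar I$, with uniformly bounded first and second derivatives, such that
$\vartheta'(0)=\vartheta'(L)=0$ and $\vartheta(y)=y$ for $\dist(y)\ge1/4$. We apply
\eqref{kato} to $\Phi=q\otimes f$ and $P=P_1(x-\vartheta(y))$, and we integrate by parts. There
are no boundary terms, since $\Phi=0$ for $x=0,L$ and $P_y=0$ for $y=0,L$. Where
$\dist(y)\ge1/4$,
\[
-\Delta P-b\cdot\nabla P-\tfrac14|\nabla P|^2\ge(-2c+7c-c)|P_1'|\gtrsim e^{-c|x-y|}.
\]
Elsewhere both sides are $O(e^{-c\dist(x)})$. This region contributes at most $CN(q)N(f)$, by
Lemma \ref{l:dir} and \eqref{mass}.
\end{proof}

\begin{lem}\label{l:area}
Let $\Phi$ be a density on $I^2$ with drift $(\hat\lambda_i(x),\hat\lambda_i(y))$, and assume
that $\Phi=0$ on the diagonal $x=y$. Then
\[
\kn\Phi+\int_0^T\!\!\int_I|\Phi_x(t,y,y)|\,dy\,dt\lesssim N(\Phi).
\]
\end{lem}

\begin{proof}
Take $P=1-e^{-\gamma|x-y|}$ in \eqref{kato}, with $\gamma\ge c$, and integrate by parts on the
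two triangles. The terms on the diagonal vanish. Those on $\partial\Omega$ are nonnegative,
because $\partial_{\mathbf n}P\ge0$. Since $|\hat\lambda_i(x)-\hat\lambda_i(y)|\le c/2$, off the
diagonal we have
\[
-\Delta P-b\cdot\nabla P-\tfrac14|\nabla P|^2\ge\gamma^2e^{-\gamma|x-y|}.
\]
Hence $\gamma^2\iint e^{-\gamma|x-y|}|\Phi|\le2N(\Phi)$. We first take $\gamma=c$ and then let
$\gamma\to\infty$.
\end{proof}

Finally, since $L\ge1$, we have $|f(y)|\lesssim\int_Ie^{-c|x-y|}(|f|+|f_x|)\,dx$. Therefore
\begin{equation}\label{point}
\iint|fq|\lesssim\kn{f\otimes q}+\kn{f_x\otimes q}.
\end{equation}

\subsection{Estimate of the source terms}

By \eqref{eqh}, the components $h_i$ of any smooth $z=Rh$ are densities with drift
$\hat\lambda_i$, flux $g_i$ and $F=0$. We write $N(h)=\sum_iN(h_i)$, and we set
\[
\Sigma=\Sigma(T)=\delta+N(v)+N(p).
\]

\begin{lem}\label{l:bil}
We have $\cI(v,w)\lesssim\Sigma^2$, and $\kn{w_i\otimes v_j}\lesssim\Sigma^2$ for
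$i\not\sim j$. If $z=Rh$ vanishes at $x=0,L$, then
\[
\cI(h,g)+\sum_{i\not\sim j}\iint|h_iv_j|\lesssim\Sigma N(h).
\]
\end{lem}

\begin{proof}
We always split $w=p+r$. The terms with $r$ are harmless, because
$\iint|r_i\otimes f|\lesssim\delta\sup_t\|f\|_1$ by \eqref{r}.

Let $i\sim j$. Denoting by $J^x$ the first component of the flux, we have the identity
\begin{equation}\label{id}
g_i\otimes v_j-h_i\otimes w_j=J^x[h_i\wedge v_j]-h_i\wedge w_j.
\end{equation}
The densities $h_i\wedge v_j$ and $h_i\wedge p_j$ vanish on the diagonal. By Lemma
\ref{l:area}, and by Lemma \ref{l:grad} with $\omega=e^{-c|x-y|}$, the right hand side has norm
$\kn\cdot\lesssim\Sigma N(h)$. No boundary condition on $h$ was used, so this applies to $h=v$
too.

Let $i\not\sim j$. Lemma \ref{l:trans} gives $\kn{p_i\otimes v_j}\lesssim\Sigma^2$. Hence
$\kn{w_i\otimes v_j}+\kn{v_i\otimes w_j}\lesssim\Sigma^2$, and the first two claims follow. If
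$h$ vanishes at the boundary, Lemmas \ref{l:trans} and \ref{l:grad} give
\[
\kn{h_i\otimes p_j}+\kn{h_i\otimes v_j}+\kn{h_{ix}\otimes v_j}+\kn{g_i\otimes v_j}\lesssim\Sigma N(h).
\]
Together with \eqref{point}, this proves the last claim.
\end{proof}

\begin{proof}[Proof of \eqref{bv}]
Suppose that \eqref{apriori} holds on $[0,T]$ and that $\Sigma\le1$. By \eqref{r} and Lemmas
\ref{l:dir} and \ref{l:bil}, $\cE\lesssim\Sigma$. The initial datum and the boundary flux of $v$
have integral $\lesssim\delta$. Thus \eqref{eqh} and \eqref{src} give
\[
N(v)\lesssim\delta+\Sigma^2.
\]
In the same way, using Lemma \ref{l:dir} for the boundary flux and \eqref{r} for $\cL(Rp)$,
\[
N(p)\lesssim\delta+\Sigma^2+\iint|Q(u_x,Rp)|.
\]
Since $Q$ is antisymmetric, $|Q(u_x,Rp)|\lesssim\sum_{i,j}|v_ip_j-v_jp_i|$. The terms with
$i\not\sim j$ have integral $\lesssim\Sigma^2$ by Lemma \ref{l:bil}. Let $i\sim j$. Near the
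boundary, Lemmas \ref{l:dir} and \ref{l:grad} give
\[
\iint_{\{\rho<1\}}|v||p|\lesssim\Sigma\iint e^{-c\dist(x)}\big(|p|+|p_x|\big)\lesssim\Sigma^2.
\]
On $\{\rho=1\}$ we write $p=\chi w-R^{-1}w^\flat$. By \eqref{r}, the corrector contributes at
most $C\Sigma\delta$. Since $\hat\lambda_i=\hat\lambda_j$, we have
$v_iw_j-v_jw_i=v_iv_{jx}-v_jv_{ix}$. The modulus of this function has integral
$\lesssim\Sigma^2$, by Lemma \ref{l:area} applied to $v_i\wedge v_j$.

We have proved that $\Sigma\le1$ implies $\Sigma\le C(\delta+\Sigma^2)$. The function
$\Sigma(T)$ is continuous and $\Sigma(0)\lesssim\delta$. If $\delta_1$ is small, it follows that
\begin{equation}\label{final}
N(v)+N(p)+\cE\lesssim\delta,\qquad\cI(v,w)\lesssim\delta^2.
\end{equation}
In particular $\|u_x(t)\|_1\lesssim\delta$ and
$\|u(t)\|_\infty\le\delta+\|u_x(t)\|_1\lesssim\delta$. So \eqref{apriori} holds with
$\delta_0/2$ in place of $\delta_0$. By continuity, \eqref{apriori} and \eqref{final} hold for
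every $T$.
\end{proof}

\section{Stability estimates}\label{s:stab}

\subsection{Stability with respect to initial and boundary data}

\begin{pro}\label{p:lin}
Assume (H1) and (H2). If $z$ is smooth and vanishes at $x=0,L$, then
\begin{equation}\label{linest}
\|z(T)\|_1\lesssim\|z(s)\|_1+\int_s^T\|\cL z\|_1\,dt,\qquad0\le s\le T.
\end{equation}
If moreover $\cL z=0$ and $\det A(0)\ne0$, then $\|z(T)\|_1\lesssim(L/T)\|z(0)\|_1$.
\end{pro}

\begin{proof}
Let $z=Rh$. By (H2), either $Q=0$, or $i\ne j$ implies $i\not\sim j$. In both cases
\begin{equation}\label{Q}
|Q(u_x,Rh)|\lesssim\sum_{i\not\sim j}|h_iv_j|.
\end{equation}
By \eqref{eqh}, \eqref{src}, \eqref{final} and Lemmas \ref{l:dir} and \ref{l:bil},
\[
N(h)\lesssim\|z(0)\|_1+\iint|\cL z|+\delta N(h).
\]
The last term can be absorbed, and we get \eqref{linest} for $s=0$. The same argument applies
on $[s,T]$. Indeed, by \eqref{mass}, passing to a subinterval at most doubles $N(v)$ and $N(p)$.

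If $\det A(0)\ne0$, then $|\hat\lambda_i|\ge7c$ for all $i$. In \eqref{kato} take $P=cx/L$ if
$\lambda_i^\ast<0$ and $P=c(1-x/L)$ if $\lambda_i^\ast>0$. We get
$\iint|z|\lesssim LN(h)\lesssim L\|z(0)\|_1$. On the other hand,
$T\|z(T)\|_1\lesssim\iint|z|$ by \eqref{linest}.
\end{proof}

To prove \eqref{stab}, join two regular data by a segment. The derivative $z$ of the solution
along the segment solves $\cL z=0$, and its data are the differences of the given ones. Let
$z^\flat$ be the corrector with the boundary values of $z$. Then $z-z^\flat$ vanishes at the
boundary and $\cL(z-z^\flat)=\mu z^\flat$. Lemma \ref{l:flat} and \eqref{linest} give
\[
\|z(t)\|_1\lesssim\|z(0)\|_1+\int_0^t\kappa(t-s)\big(|z(s,0)|+|z(s,L)|\big)ds.
\]
We integrate along the segment and return to the original variables. This proves \eqref{stab}.
In the same way, if $\det A(0)\ne0$ and the two solutions have the same boundary data,
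\begin{equation}\label{decay}
\|u^\ee(t)-v^\ee(t)\|_{L^1}\lesssim\frac lt\,\|\bar u_0-\bar v_0\|_{L^1}.
\end{equation}

\subsection{Stability with respect to time}

Here only (H1) is used. Let $f=u(t)-u(s)$ and $a=|t-s|^{1/2}$. Let $\phi$ be the mollification
at scale $a$ of $1_{\{\dist>a\}}f/|f|$. By \eqref{bv}, $\|f\|_1\le\int\phi\cdot f+C\delta a$.
Testing \eqref{resc} with $\phi$ gives $\int\phi\cdot f\lesssim\delta|t-s|(1+1/a)$. After
rescaling we obtain \eqref{time}. The proof of Theorem \ref{T1} is complete.

\section{The vanishing viscosity limit}\label{s:lim}

In this section we assume (H1) and (H2). The main step is the following estimate.

\begin{pro}\label{p:eps}
Let $z$ be a smooth solution of $\cL z=u_{xx}$ with zero initial and boundary data. If
$1\le T\le L^3$, then $\|z(T)\|_1\lesssim\delta T^{2/3}$.
\end{pro}

We set $K=T^{1/3}$, so that $1\le K\le L$ and $T/K=K^2$. By \eqref{mass}, every density
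satisfies
\begin{equation}\label{TK}
\frac1K\iint|\Phi|\le K^2N(\Phi).
\end{equation}

\subsection{Estimates on wide strips}

\begin{lem}\label{l:wide}
Let $\Pi$ and $\Gamma$ be real densities with the same drift and with $F=0$. Let $d=x$ or
$d=x-L$ if $\Omega=I$, and $d=x-y$ if $\Omega=I^2$. If
\[
N(\Pi)+N(\Gamma)+\iint\big|\nabla d\cdot J[\Pi]-\Gamma\big|\le B,
\]
then $\iint_{\{|d|\le K\}}\big(|\Gamma|+|J[\Gamma]|\big)\lesssim BK^2$.
\end{lem}

\begin{proof}
Let $a=K\arctan(d/K)$ and $\omega=(1+d^2/K^2)^{-1}$, so that $\nabla a=\omega\nabla d$. Consider
the density
\[
\Phi=(\Phi_1,\Phi_2)=(K^2\Gamma+a\Pi,\ K\Pi).
\]
By \eqref{mult}, $F=(-\Pi\nabla a,0)$, and hence $|F|^2/|\Phi|\le2|\Pi|/K$. The source equals
$(-\omega\Gamma,0)$, up to terms of $L^1$ norm $\lesssim BK^2$. The initial datum and the
boundary flux also have norm $\lesssim BK^2$. The signed form of \eqref{mass}, together with
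\eqref{TK}, gives
\[
\iint\omega\,\Gamma\,\frac{\Phi_1}{|\Phi|}\lesssim BK^2.
\]
If $K|\Gamma|>4|\Pi|$, then $\Phi_1$ has the sign of $\Gamma$ and
$|\Phi_1|\ge K^2|\Gamma|/2\ge|\Phi_2|$. Therefore
$\Gamma\Phi_1/|\Phi|\ge|\Gamma|/2-6|\Pi|/K$ at every point. By \eqref{TK} we get
$\iint\omega|\Gamma|\lesssim BK^2$. Lemma \ref{l:grad} gives the same bound for
$\iint\omega|J[\Gamma]|$.
\end{proof}

Taking $\Pi=v_i$ and $\Gamma=p_i$, and using \eqref{r} and \eqref{final}, we obtain
\begin{equation}\label{wide1}
\iint_{\{\dist(x)\le K\}}|w|\lesssim\delta K^2.
\end{equation}
Next take $\Pi=v_j\otimes v_i$ and $\Gamma=p_j\otimes v_i-v_j\otimes p_i$. We have
\[
\begin{split}
\nabla d\cdot J[\Pi]=J[v_j]\otimes v_i-v_j\otimes w_i&=\Gamma+r_j\otimes v_i-v_j\otimes r_i,\\
J[p_j]\otimes v_i-p_j\otimes w_i&=J^x[\Gamma]+r_j\otimes p_i-p_j\otimes r_i.
\end{split}
\]
So the lemma applies with $B\lesssim\delta^2$, and it yields
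\begin{equation}\label{wide2}
\iint_{\{|x-y|\le K\}}\big|J[q]\otimes v_i-q\otimes w_i\big|\lesssim\delta^2K^2
\qquad\text{for }q=v_j\text{ and }q=p_j.
\end{equation}

\subsection{The derivative with respect to the viscosity}

\begin{proof}[Proof of Proposition \ref{p:eps}]
Let $\eta$ solve the diagonal system
\[
\eta_t=G_x,\qquad G=\eta_x-\Lambda\eta+v,
\]
with zero initial and boundary data. It is smooth, because $v$ vanishes to infinite order at
the corners. Each $\eta_i$ is a density with flux $G_i$, with $F=v_i$ and with $S=0$. Since
$RG=(R\eta)_x-A(u)R\eta+u_x$, we have
\begin{equation}\label{resid}
\cL(z-R\eta)=R_xG-R_t\eta+Q(u_x,R\eta).
\end{equation}
We shall prove that
\begin{equation}\label{goal}
\sup_t\|\eta\|_1\lesssim\delta K^2,\qquad
\cI(\eta,G)+\iint|Q(u_x,R\eta)|\lesssim\delta^2K^2.
\end{equation}
The proposition then follows from \eqref{resid}, \eqref{src} and \eqref{linest}.

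Fix a smooth function $\varphi_1:\R\to\mathbb C$ such that $\varphi_1(s)=s+\mathrm is^2$ near
$0$, $\varphi_1(s)=\mathrm i$ for $|s|\ge1/3$, and $\Ima\varphi_1(s)>0$ for $s\ne0$. Set
$\varphi(s)=K\varphi_1(s/K)$. Then
\begin{equation}\label{phi}
|\varphi|\lesssim K,\quad|\varphi'|\lesssim1_{\{|s|\le K\}},\quad|\varphi''|\lesssim\frac1K,\quad
|1-\varphi'|\lesssim\frac{|s|}K,\quad|1-\varphi'|^2\lesssim\frac{\Ima\varphi}K.
\end{equation}
Let $\psi(x)=\varphi(x)$ for $x\le L/2$ and $\psi(x)=\varphi(x-L)$ for $x\ge L/2$. This function
is smooth because $K\le L$. At $x=0,L$ we have $\psi=0$ and $\psi'=1$.

\emph{Step 1: the size of $\eta$.} Consider the complex density $\xi_i=\eta_i+\psi v_i$. By
\eqref{mult},
\[
J[\xi_i]=G_i+\psi w_i,\qquad F=(1-\psi')v_i,\qquad S=\psi S_{v_i}-\psi'w_i.
\]
Both $\xi_i$ and $F$ vanish at the boundary. Since $|\xi_i|\ge|v_i|\Ima\psi$, \eqref{phi} gives
\begin{equation}\label{Fxi}
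\frac{|F|^2}{|\xi_i|}\lesssim\frac{|v_i|}K,\qquad|F|\lesssim|\xi_i|+\frac{|v_i|}K.
\end{equation}
By \eqref{TK} and \eqref{wide1}, $N_0(\xi_i)\lesssim\delta K^2$. Lemma \ref{l:dir} gives
$N(\xi_i)\lesssim\delta K^2$. Hence
\begin{equation}\label{eta}
\sup_t\|\eta\|_1+\int_0^T\big(|G(t,0)|+|G(t,L)|\big)dt\lesssim\delta K^2.
\end{equation}

\emph{Step 2: different families.} Let $i\not\sim j$. By Lemma \ref{l:trans} and \eqref{r},
\[
\kn{\xi_i\otimes v_j}+\kn{\xi_i\otimes w_j}\lesssim\delta^2K^2.
\]
The density $\xi_i\otimes v_j$ has $F=\big(((1-\psi')v_i)\otimes v_j,\,0\big)$. Using
$v_x=w+\Lambda v$, \eqref{phi} and \eqref{Fxi}, we find
\[
|F|+|\nabla F|\lesssim|\xi_i\otimes v_j|+\frac1K|v_i\otimes v_j|+|w_i\otimes v_j|+|v_i\otimes w_j|.
\]
The right hand side has norm $\kn\cdot\lesssim\delta^2K^2$, by \eqref{TK} and Lemma
\ref{l:bil}. So Lemma \ref{l:grad} gives
\[
\kn{\xi_{ix}\otimes v_j}+\kn{J[\xi_i]\otimes v_j}\lesssim\delta^2K^2.
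\]
We now write
\[
G_i\otimes v_j-\eta_i\otimes w_j=J[\xi_i]\otimes v_j-\xi_i\otimes w_j
-\psi(x)\big(w_i\otimes v_j-v_i\otimes w_j\big).
\]
The last term has norm $\lesssim K\cI(v,w)$. Thus the terms of $\cI(\eta,G)$ with
$i\not\sim j$ satisfy \eqref{goal}. Moreover $Q(u_x,R\eta)=Q(u_x,R\operatorname{Re}\xi)$,
because $Q(u_x,u_x)=0$. By \eqref{Q} and \eqref{point},
$\iint|Q(u_x,R\eta)|\lesssim\delta^2K^2$.

\emph{Step 3: the same family.} Let $i\sim j$. For a real function $q$ define
\[
D(q)=\eta_i\wedge q+\varphi(x-y)\,q\otimes v_i.
\]
In place of \eqref{id} we have the identity
\begin{equation}\label{id2}
G_i\otimes v_j-\eta_i\otimes w_j=J^x[D(v_j)]-D(p_j)-D(r_j).
\end{equation}
By \eqref{r} and \eqref{eta}, $\iint|D(r_j)|\lesssim\delta^2K^2$. Let now $q=v_j$ or $q=p_j$.
Then $D(q)$ is a density, and by \eqref{mult}
\[
F=(v_i\wedge q,\ 0)+\big(1-\varphi'(x-y)\big)\,(q\otimes v_i)\,(1,-1).
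\]
Its source is
\[
\eta_i\wedge S_q+\varphi(x-y)\,S_{q\otimes v_i}-\varphi'(x-y)\big(J[q]\otimes v_i-q\otimes w_i\big),
\]
which has $L^1$ norm $\lesssim\delta^2K^2$ by \eqref{eta} and \eqref{wide2}. The initial datum
and the boundary flux satisfy the same bound, by \eqref{final} and \eqref{eta}. Consider the
density
\[
\Phi=\big(D(q),\ K\,v_i\wedge q\big).
\]
It vanishes on the diagonal. It satisfies $|\Phi|\ge K|v_i\wedge q|$ and
$|\Phi|\ge|q\otimes v_i|\Ima\varphi(x-y)$. By \eqref{phi},
\[
\frac{|F|^2}{|\Phi|}\lesssim\frac{|v_i\wedge q|+|q\otimes v_i|}K.
\]
Hence $N(\Phi)\lesssim\delta^2K^2$, and Lemma \ref{l:area} gives $\kn\Phi\lesssim\delta^2K^2$.

It remains to bound the flux. Lemmas \ref{l:area} and \ref{l:grad} give
$\kn{v_i\wedge q}+\kn{\nabla(v_i\wedge q)}\lesssim\delta^2$. The function $(1+|s|)e^{-c|s|}$ is
bounded, so by \eqref{phi}
\[
\kn F+\kn{\nabla F}\lesssim\delta^2+\frac1K\iint\big(|q\otimes v_i|+|\nabla(q\otimes v_i)|\big)
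\lesssim\delta^2K^2.
\]
In the last inequality we used Lemma \ref{l:grad} with $\omega\equiv1$, and \eqref{TK}. Applying
Lemma \ref{l:grad} to $\Phi$ we get $\kn{J[\Phi]}\lesssim\delta^2K^2$. By \eqref{id2}, this
completes the proof of \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Fix regular data for \eqref{vv}. In the rescaled variables, $\ee\partial_\ee u^\ee$ solves
$\cL z=u_{xx}$ with zero data. If $\ee\le t$ and $\ee^2t\le l^3$, Proposition \ref{p:eps} with
$T=t/\ee$ gives
\[
\|\partial_\ee u^\ee(t)\|_{L^1(0,l)}\lesssim\delta\,(t/\ee)^{2/3}.
\]
Both conditions remain true when $\ee$ decreases. Hence
$\|u^\ee(t)-u^{\ee'}(t)\|_{L^1}\lesssim\delta\ee^{1/3}t^{2/3}$ for all $\ee'<\ee$. By
Proposition \ref{p:short} this extends to all data in $\cD_\delta$. So the limit $\cS_t[\du]$
exists, and \eqref{rate} holds in this range. If $t<\ee$, \eqref{rate} follows from
\eqref{time}. If $t\ge\ee$ and $\ee^2t>l^3$, then $\ee^{1/3}t^{2/3}>l$, and \eqref{rate} follows
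from \eqref{bv}.

Letting $\ee\to0^+$ in \eqref{time} and \eqref{stab} we obtain \eqref{lip}. We now reduce
$\delta_1$, so that all the above results apply to data of the size appearing in \eqref{bv}. The
viscous solutions have the semigroup property by uniqueness. By \eqref{stab} it passes to the
limit.

Finally let $\det A(0)\ne0$, and denote by $a(t)$ the left hand side of \eqref{rate}. Compare
both $u^\ee$ and its limit with the viscous solution that starts at time $s$ from $\cS_s[\du]$.
If $\tau=C_0l$ and $C_0$ is a large constant, \eqref{decay} and \eqref{rate} give
\[
a(s+\tau)\le\tfrac12a(s)+C\delta\,\ee^{1/3}l^{2/3}.
\]
Since $a\lesssim\delta\ee^{1/3}l^{2/3}$ on $[0,\tau]$, the same bound holds for all times.
\qed

\appendix
\section{Appendix}

\subsection{Proof of Proposition \ref{p:ker}}\label{a:ker}

Let $G(t,x)$ be the heat kernel on $\R$ and let $\hat G(t,x)=t^{-1/2}e^{-x^2/8t}$. The function
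$E(t)f$ is the convolution of $G$ with the odd $2L$-periodic extension of $f$. This gives
\eqref{k1}.

By comparison with the half line, the kernel of $E(t)$ satisfies
\begin{equation}\label{half}
0\le E(t,x,y)\le G(t,x-y)\big(1-e^{-xy/t}\big).
\end{equation}
If $y\le\sqrt t$, then $xy/t\le(y/\sqrt t)(1+|x-y|/\sqrt t)$. Arguing in the same way at $L$, we
get
\[
E(t,x,y)\lesssim\min\{1,\kappa(t)\rho(y)\}\,\hat G(t,x-y).
\]
The first bound in \eqref{k2} follows, since $\rho(x)\le\rho(y)+|x-y|$ and $|x|\hat G$ is
bounded. For the second one, extend $f$ and $\rho$ as even $2L$-periodic functions. Then
$E(t)f_x=G_x*f$. Hence $\|E(t)f_x\|_1\lesssim t^{-1/2}\|f\|_1$, and
\[
\rho\,|E(t)f_x|\lesssim|G_x|*(\rho|f|)+\hat G*|f|
\lesssim t^{-1/2}\|\rho f\|_\infty+\big(t^{-1/2}+L^{-1}\big)\|f\|_1.
\]

By the maximum principle $\Upsilon$ is monotone in $x$, so $\|\Upsilon_x\|_1=1$. Finally,
$\Upsilon_t(t,x)=E_y(t,x,0)$ lies between $0$ and $xG(t,x)/t$, by \eqref{half}. This gives
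\eqref{k3}.

\subsection{Proof of Theorem \ref{T3}(i)}\label{a:sharp}

Consider near $u^\ast=0$ the system
\[
u_{1t}-u_{1x}=\ee u_{1xx},\qquad u_{2t}+(u_1u_2)_x=\ee u_{2xx},\qquad
u_{3t}+(u_3+u_2^2)_x=\ee u_{3xx}.
\]
The speeds are $-1$, $u_1$, $1$, and all the fields are linearly degenerate. We shall use
oscillations of $u_1$ to modulate a wide boundary layer in $u_2$, which then emits waves of the
third family.

In this section the constants may depend on $\delta$, and $t\in[0,1]$. For a large integer $k$
set
\[
\nu=\frac1{2\pi k},\qquad\alpha(s)=\delta\nu\big(2+\cos(s/\nu)\big).
\]
The data of $u_1$ are the traces of $-\alpha(t+x)$, kept constant for $t>1$. We take
$u_2(t,0)=\delta$, and all the other data equal to zero. These data belong to $\cD_{3\delta}$
and do not depend on $\ee$. We write
\[
\ee=\theta\nu^3\quad(0<\theta\le1),\qquad\ell=\ee/\nu=\theta\nu^2,\qquad
\varrho=\nu^2+\theta^2\nu.
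\]

\emph{The first two components.} By the maximum principle,
$-3\delta\nu\le u_1\le-\delta\nu$. The function $u_1+\alpha(t+x)$ has zero data and solves the
first equation with a source $O(\ell)$. Hence it is $O(\ell)$. The local gradient estimate in
the variables $(t/\ee,x/\ee)$ then gives $|u_{1x}|\lesssim\ell/\ee=1/\nu$.

Let $B=\delta(1-x/3)e^{-\alpha(t)x/\ee}$ and $q=u_2-B$. The function $q$ is bounded by
\eqref{bv}, vanishes at $x=0,3$, and equals $-B$ at $t=0$. It solves
$q_t+(u_1q)_x-\ee q_{xx}=f$, where
\[
f=\Big(\frac{\alpha'x}\ee-u_{1x}+\frac{\alpha(u_1+\alpha)}\ee\Big)B
+\frac\delta3(u_1+2\alpha)e^{-\alpha x/\ee},\qquad\alpha=\alpha(t).
\]
Since $|u_1+\alpha(t)|\lesssim x+\ell$, we have
$|f|\lesssim\nu^{-1}(1+x/\ell)e^{-\delta x/\ell}$. The inequality
$\frac d{dt}\int x|q|\le\int u_1|q|+\int x|f|$ and the energy estimate give, in turn,
\begin{equation}\label{q}
\iint|q|\lesssim\frac{\ell^2}{\nu^2}=\theta^2\nu^2,\qquad
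\ee\iint q_x^2\lesssim\ell+\frac1\nu\iint|q|\lesssim\varrho.
\end{equation}
Let $m(x)=1-e^{-x/\ee}$. Since $q(x)^2\le x\int q_x^2$ and $|B-\delta|\lesssim\nu x/\ee$,
\begin{equation}\label{q2}
\iint m'(u_2-\delta)^2\lesssim\varrho.
\end{equation}

\emph{The emitted waves.} The function $W=u_3+2\delta u_2$ solves
\[
W_t+(W+\Psi)_x=\ee W_{xx},\qquad\Psi=u_2^2-2\delta u_2+2\delta u_1u_2.
\]
Let $g(s)=\sin^3(s/\nu)$ for $s\ge0$ and $g(s)=0$ for $s<0$. We test with $\Theta=g(t-x)m(x)$,
which vanishes for $x=0$ and for $x\ge t$. As $m'+\ee m''=0$,
\begin{equation}\label{Theta}
\Theta_t+\Theta_x+\ee\Theta_{xx}=\ee g''m-2\ee g'm'.
\end{equation}
The integral of \eqref{Theta} against $W$ is $O(\ee/\nu)=O(\ell)$. For the first term this
follows from one integration by parts and \eqref{bv}. The boundary term is
$\int\ee\Theta_x(t,0)W(t,0)\,dt=2\delta^2\int_0^1g=0$. Therefore
\[
\mathcal W(\ee):=\int_0^3g(1-x)W(1,x)\,dx=\iint g(t-x)m'\Psi-\iint g'(t-x)m\Psi+O(\varrho).
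\]
In the first integral we replace $g(t-x)$ by $g(t)$, with an error $O(\ell)$. We also have
\[
\Psi=-\delta^2-2\delta^2\alpha(t)+O\big((u_2-\delta)^2+\nu^2+x\big).
\]
Since $\int_0^1g=\int_0^1g\alpha=0$, the first integral is $O(\varrho)$ by \eqref{q2}.

In the second integral we replace $\Psi$ by $B^2-2\delta B$. The error is
$\lesssim\nu^{-1}\iint(|q|+\nu|u_2|)\lesssim\varrho$, by \eqref{q}. We then replace $g'(t-x)m$ by
$g'(t)$, with an error $O(\ell^2/\nu^2+\ee/\nu)=O(\varrho)$. Since
$\int(B^2-2\delta B)\,dx=-3\delta^2\ee/(2\alpha)+O(\ell^2)$, we arrive at
\[
\mathcal W(\ee)=\frac{3\delta^2\ee}2\int_0^1\frac{g'}\alpha\,dt+O(\varrho)
=-c_0\theta\nu+O(\nu^2+\theta^2\nu),\qquad
c_0=\frac{3\delta}{4\pi}\int_0^{2\pi}\frac{\sin^4s}{(2+\cos s)^2}\,ds>0.
\]
The constants are independent of $\theta$ and $\nu$. Letting $\theta\to0$ with $\nu$ fixed, we
see that the same functional of $\cS_1[\du]$ is $O(\nu^2)$. Now fix $\theta$ small. For all
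large $k$,
\[
\|u^\ee(1)-\cS_1[\du]\|_{L^1}\gtrsim\theta\nu=\theta^{2/3}\ee^{1/3}.
\]
Replacing $\delta$ by $\delta/3$ we obtain the statement.

\subsection{Proof of Theorem \ref{T3}(ii)}

Consider near $u^\ast=0$ the system
\[
u_{jt}+u_1u_{jx}=\ee u_{jxx}\quad(j=1,2,3),\qquad u_{4t}+u_{4x}+u_2u_{3x}=\ee u_{4xx}.
\]
The eigenvalues are $u_1$, with multiplicity three, and $1$. The matrix $A(u)-u_1\Id$ has rank
one, so (H1) holds. Let $x_k=2^{-k^2}$, and let $\mathcal A$ be the union of the intervals
$[x_{k+1},x_k]$ with $k\ge0$ even. We take
\[
u_1(0,x)=\delta\,|\mathcal A\cap[0,x]|,\qquad u_2(t,0)=\delta,\qquad u_3(t,0)=\delta\,1_{\{t>1\}},
\]
and all the other data equal to zero. By the maximum principle, $0\le u_1\le\delta x$ and
$0\le u_2,u_3\le\delta$, and $u_3$ is nonincreasing in $x$.

Let $\ee=\ee_k=x_kx_{k+1}$ and $y=x/\sqrt\ee$. The functions $U_1=u_1/\sqrt\ee$, $U_2=u_2$,
$U_3=u_3$ solve $U_{jt}+U_1U_{jy}=U_{jyy}$, and $0\le U_1\le\delta y$. Let $k\to\infty$ along the
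even integers or along the odd ones. Since $x_{k+1}\ll\sqrt{\ee_k}\ll x_k$, the initial datum of
$U_1$ converges locally uniformly to $\sigma y$. Here $\sigma=\delta$ in the first case and
$\sigma=0$ in the second.

By local parabolic estimates, subsequences of $U_j$ converge locally uniformly in
$\{t\ge0,\ y\ge0\}$, away from the points $(0,0)$ and $(1,0)$. The derivatives $U_{jy}$ converge
locally uniformly in the interior. We identify the limits, which we still call $U_j$. The
function $q=U_1-\sigma y/(1+\sigma t)$ has zero data and linear growth, and it solves
$q_t+U_1q_y+\sigma q/(1+\sigma t)=q_{yy}$. Comparison with small multiples of $e^{2t}(1+y^2)$
gives $q=0$. In the variables $\tau=t/(1+\sigma t)$ and $Y=y/(1+\sigma t)$, the functions $U_2$
and $U_3$ are then bounded solutions of the heat equation. Thus, for $t>1$,
\[
U_2=\delta\operatorname{erfc}\frac Y{2\sqrt\tau},\qquad
U_3=\delta\operatorname{erfc}\frac Y{2\sqrt{\tau-\tau(1)}},
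\]
and a Gaussian integral gives
\[
-\int_0^\infty U_2U_{3y}\,dy=\frac{2\delta^2}\pi\arctan\sqrt{\frac\tau{\tau-\tau(1)}}
=\frac{2\delta^2}\pi\arctan\sqrt{\frac{(1+\sigma)t}{t-1}}.
\]
For $t>1$ the nonnegative measures $-U_{3y}\,dy$ have mass $\delta$, both before and after the
limit. So no mass is lost at $y=0$ or at infinity.

Take a smooth function $g\ge0$, not identically zero and supported in $]1,2[$. We test the
fourth equation with $\Theta=g(t-x)m(x)$, where $m=1-e^{-x/\ee}$. By \eqref{Theta} and
\eqref{bv},
\[
\int_0^3g(2-x)u_4(2,x)\,dx=-\int_0^2\!\!\int_0^3\Theta\,u_2u_{3x}\,dx\,dt+O(\ee).
\]
For $y>0$ we have $\Theta(t,\sqrt\ee\,y)\to g(t)$. Hence the right hand side converges to
\[
\frac{2\delta^2}\pi\int_1^2g(t)\arctan\sqrt{\frac{(1+\sigma)t}{t-1}}\,dt.
\]
This number is strictly increasing in $\sigma$. The limits along the even and the odd integers
are therefore different.

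\end{document}
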